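# Characterizations of finite order and the sample size of goodness-of-fit tests for stratified discrete data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Characterizations of probability laws are a standard source of goodness-of-fit tests, especially when normalization constants are unavailable. We show that they also govern how many observations any test needs. The problem is to test that a discrete response follows a given family in each of $K$ strata, with unknown parameters and unknown stratum probabilities. For every closed family on a finite set that has a strictly positive member, $K^{1-\delta}$ observations suffice if, and only if, the family is characterized by a kernel of finitely many observations. For every other semialgebraic family, the minimax sample size has exact order $K/\log K$. We find the exact exponent for broad classes of families, including all exponential families with an integer statistic and an unknown carrier. For the Poisson distribution, the Stein identity attains the optimal exponent $6/7$.

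## 1 Introduction

Many tests of fit start from an identity that holds precisely for the laws in the model. For discrete data, Betsch, Ebner and Nestmann (2020) obtain such identities from the density approach of Ley and Swan (2013) and turn them into tests and estimators that avoid the normalization constant. Kernel Stein discrepancies serve a similar purpose (Yang et al., 2018). These methods raise two basic questions. Is a characterization only a convenient device, or does a good test require one? And which feature of a characterization decides how good the test can be?

Rates of convergence cannot answer these questions for a single sample from a fixed family on a finite set, where the parametric rate is routine. The situation changes when the parameter varies freely between many small strata, as in the incidental parameter problem of Neyman and Scott (1948). Examples are counts whose mean depends on a categorical covariate, and series of sparse contingency tables (Zelen, 1971; Liang and Self, 1985). The parameters can then no longer be estimated, and a test has to eliminate them.

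Several hypotheses of this form have been solved, each by a separate argument. With $K$ strata and a fixed separation, testing the equality of two distributions takes order $K^{2/3}$ observations (Batu et al., 2013; Chan et al., 2014). Conditional independence of two binary variables takes order $K^{6/7}$ (Canonne et al., 2018). Testing one inequality per stratum, that is, monotonicity on a matching, takes order $K/\log K$ (Aliakbarpour et al., 2019). Levi et al. (2013) treat related properties of collections of distributions. We prove a classification that contains these three orders and applies to arbitrary families.

To illustrate the idea, take the Stein identity $(k+1)p(k+1)=\lambda p(k)$ of the Poisson law. Eliminating $\lambda$ shows that $p$ is Poisson if, and only if, the nonnegative quantity

$$
\varphi(p)=\sum_{k,\ell\ge0}2^{-k-\ell}\Big((k+1)p(k+1)p(\ell)-(\ell+1)p(\ell+1)p(k)\Big)^2 \tag{1}
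$$

vanishes. This is the expectation of a bounded function of four independent observations, and we call it a characterization of order four. A characterization of order $r$ gives a test that needs about

$$
K^{1-1/(2r-1)}
$$

observations. Our main result is the converse: without a characterization of finite order, no test saves a power of $K$. For many families we also show that the displayed exponent, with the least possible $r$, is optimal among all tests.

The proofs build on earlier ideas. Canonne et al. (2018) use a quartic kernel, and their lower bound hides matched moments behind heavy strata. We extend both devices to general families. The duality between polynomial approximation and moment matching comes from functional estimation (Valiant and Valiant, 2011; Jiao et al., 2015; Wu and Yang, 2016). McCormack (2025) relates separating polynomials to the existence of unbiased tests for one multinomial sample, and Vandermeulen and Scott (2019) study when grouped samples determine a finite mixture. The step that makes the converse general is to extrapolate polynomials from the model to its Zariski closure.

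Section 2 defines the order of a family, and Section 3 states the classification. Section 4 treats exponential families, and Section 5 contains examples. In Section 6 we return to the Poisson distribution on $\mathbb N_0$. Proofs are given in the appendix.

## 2 The foundation: characterizations of finite order

Except in Section 6, $\mathcal X$ is a finite set with $m\ge2$ elements, and $\mathcal P$ is the set of probability mass functions (pmfs) on it. For $v\in\mathbb R^{\mathcal X}$ and $u\in\mathbb N_0^{\mathcal X}$, write $|v|=\sum_x|v(x)|$, $v^u=\prod_xv(x)^{u(x)}$ and $u!=\prod_xu(x)!$. We consider families $M\subset\mathcal P$ such that

- (C1) $M$ is closed and $M\ne\mathcal P$,
- (C2) $M$ contains a strictly positive pmf $p^\circ$.

Put $\operatorname{dist}(p,M)=\min_{q\in M}|p-q|$. A *form* is a homogeneous real polynomial. On $\mathcal P$, every polynomial of degree at most $r$ agrees with a form of degree $r$. We call $M$ *algebraic* if it is the set of common zeros in $\mathcal P$ of some forms. It is *semialgebraic* if it is a finite union of sets given by finitely many polynomial equations and inequalities.

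**Definition 2.1.** (a) A *characterization of order $r$* is a kernel $g:\mathcal X^r\to\mathbb R$ such that

$$
\varphi(p)=\mathbb E\,g(X_1,\dots,X_r),\qquad X_1,\dots,X_r\ \text{i.i.d. with pmf }p,
$$

is nonnegative on $\mathcal P$ and vanishes exactly on $M$. Equivalently, it is a form $\varphi$ of degree $r$ with these properties. Let $\overline r$ be the least such order.

(b) The family is *determined at order $r$* if, for all probability measures $\mu,\nu$ on $\mathcal P$,

$$
\mu(M)=1\quad\text{and}\quad\int p^{\otimes r}\,d\mu=\int p^{\otimes r}\,d\nu\qquad\text{imply}\qquad\nu(M)=1 .
$$

Let $\underline r$ be the least such order. In both cases the minimum of the empty set is $\infty$.

By marginalization, a family determined at order $r$ is determined at every higher order. The next two results are proved in Appendix A.

**Proposition 2.2.** *Under (C1) and (C2) we have $2\le\underline r\le\overline r\le2\underline r$. These numbers are finite if, and only if, $M$ is algebraic.*

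**Proposition 2.3.** *We have $\underline r=\overline r=2s$ in each of the following cases.*

*(a) The family $M$ is the common zero set of forms of degree $s$, and some line contains $s$ distinct strictly positive members of $M$ as well as a point of $\mathcal P\setminus M$.*

*(b) The family $M$ is the zero set of an irreducible form $f$ of degree $s$, and $\nabla f(p^\circ)\neq0$.*

## 3 Minimax sample sizes via the order of a characterization

We observe i.i.d. pairs $(Z_1,X_1),\dots,(Z_n,X_n)$ in $\{1,\dots,K\}\times\mathcal X$ with pmf $w_zp_z(x)$. Both the stratum probabilities $w_z$ and the conditional pmfs $p_z$ are unknown. The testing problem is

$$
\mathbf H_0:\ D=0\qquad\text{against}\qquad\mathbf H_1:\ D\ge\varepsilon,\qquad D=\sum_{z=1}^Kw_z\operatorname{dist}(p_z,M).
$$

For pmfs $p,q$ and numbers $a,b\ge0$ we have $|ap-bq|\ge|a-b|$, and therefore

$$
a\,|p-q|\le2\,|ap-bq|. \tag{2}
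$$

Hence $D$ lies between the $\ell^1$-distance of the joint law from the hypothesis and twice that distance.

Let $n^*(K,\varepsilon)$ be the least $n$ for which some test, possibly randomized, has both error probabilities at most $1/3$. Throughout, $\varepsilon$ is fixed and $K\to\infty$. Constants in $\lesssim$ and $\asymp$ may depend on the family and on $\varepsilon$. The following is our main result, and it is proved in Appendices B and C.

**Theorem 3.1 (Classification).** *Let $M$ satisfy (C1) and (C2). There is an $\varepsilon_0>0$ such that the following holds for every $\varepsilon\in(0,\varepsilon_0]$.*

*(a) If $M$ has a characterization of finite order, then*

$$
K^{1-1/(2\underline r-1)}\ \lesssim\ n^*(K,\varepsilon)\ \lesssim\ K^{1-1/(2\overline r-1)} .
$$

*(b) If it has none, then $n^*(K,\varepsilon)=K^{1-o(1)}$ and $n^*(K,\varepsilon)\lesssim K/\log K$.*

*(c) If it has none and $M$ is semialgebraic, then $n^*(K,\varepsilon)\asymp K/\log K$.*

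The test in (a) is simple. Divide the observations of each stratum into disjoint blocks of size $\overline r$, sum the kernel over all blocks, and reject if the sum exceeds a constant times $\sqrt n$.

The bounds in (a) coincide for all families covered by Proposition 2.3. We do not know the exact exponent for an algebraic family with $\underline r<\overline r$. If the design is known, however, $\underline r$ gives the exact answer in every case. The proof is in Appendix D.

**Theorem 3.2 (Known designs).** *Let $M$ satisfy (C1) and (C2).*

*(a) Suppose that $\underline r<\infty$ and that the $w_z$ are known. For all sufficiently small $\varepsilon$, the minimax sample size, maximized over the weights, has exact order $K^{1-1/\underline r}$.*

*(b) Suppose that each stratum contributes exactly $k$ independent observations, and put $w_z=1/K$ in $D$. Tests whose error probabilities tend to zero uniformly exist for every $\varepsilon>0$ if, and only if, $k\ge\underline r$.*

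**Remark 3.3 (Non-normalized models).** Forms are homogeneous, so whether one vanishes on a model can be checked on unnormalized weights. A family on $\mathbb N_0$ enters our setting by conditioning on a finite window, which preserves the ratios $p(k+1)/p(k)$ inside the window. If these ratios are rational functions of a parameter in a semialgebraic set, the closure of the family is semialgebraic by the Tarski–Seidenberg theorem. It then falls under (a) or (c) of Theorem 3.1.

## 4 Exponential families and unknown carriers

Let $W$ be a proper subspace of $\mathbb R^{\mathcal X}$ that contains the constants. One should think of the span of $1$ and the components of a sufficient statistic. For a strictly positive function $h$, the *carrier*, let $M_h$ be the closure of

$$
\big\{he^y/|he^y|\ :\ y\in W\big\}.
$$

Call $W$ *rational* if it is spanned by integer vectors.

**Proposition 4.1.** *The family $M_h$ has a characterization of finite order if, and only if, $W$ is rational.*

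For rational $W$, a *circuit* is an integer vector $u\in W^\perp$ with coprime entries whose support is minimal among the nonzero vectors of $W^\perp$. Its positive and negative parts satisfy $|u^+|=|u^-|$, and this number is its *degree*. Let $c$ be the largest degree of a circuit.

Now suppose that the carrier is common to all strata but unknown. The testing problem is as before, with

$$
D=\inf_h\sum_{z=1}^Kw_z\operatorname{dist}(p_z,M_h).
$$

**Theorem 4.2 (Unknown carrier).** *If $W$ is rational, then for all sufficiently small $\varepsilon$,*

$$
n^*(K,\varepsilon)\asymp K^{1-1/(4c-1)} .
$$

Both results are proved in Appendix E. The optimal test evaluates no normalization constant and estimates no stratum parameter.

## 5 Examples

We start with the three known orders and then turn to count models. In each case $\varepsilon$ is sufficiently small.

**Example 5.1 (Linear and quadratic identities).** A family given by linear equations has order $2$ by Proposition 2.3(a), so $n^*\asymp K^{2/3}$. Closeness testing corresponds to $M=\{(1/2,1/2)\}$.

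Now let $M$ be given by quadratic equations, and suppose it has two strictly positive members whose midpoint is not in $M$. Then its order is $4$, and $n^*\asymp K^{6/7}$. This covers independence in a table of any fixed size. It also covers the families $p(k)\propto h(k)\lambda^k$ on $\{0,\dots,R\}$, $R\ge2$, with known $h$, such as the binomial and the truncated Poisson and geometric laws.

In contrast, $M=\{p:p(1)\le p(2)\}$ is not algebraic, and Theorem 3.1(c) gives $n^*\asymp K/\log K$.

**Example 5.2 (Negative binomial distribution).** On $\{0,\dots,R\}$, $R\ge2$, the family with both parameters free is the closure of the laws

$$
p(k)\propto\frac{a(a+b)\cdots(a+(k-1)b)}{k!},\qquad a>0,\quad0<b<1 .
$$

It is semialgebraic, and its members satisfy $2p(0)p(2)\ge p(1)^2$. A form that vanishes on it vanishes identically in $(a,b)$. In particular it vanishes at $a=1$, $b=-1/(2R)$, which gives a pmf that violates the inequality. Thus there is no characterization of finite order, and $n^*\asymp K/\log K$. By Theorem 3.2(b), no fixed number of replicates per stratum allows a test that is consistent for every $\varepsilon$. For the truncated Poisson family, four replicates are necessary and sufficient.

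**Example 5.3 (Exponential-polynomial models).** Let $p(k)\propto\exp(\vartheta_1k+\dots+\vartheta_dk^d)$ on $\{1,\dots,R\}$, with $R\ge d+2$ and $\vartheta\in\mathbb R^d$. The space $W$ is rational, so a power of $K$ can be saved. For $R=d+2$ the only circuit, up to sign, is the difference of order $d+1$, which has degree $2^d$. Lemma E.1 and Proposition 2.3(b) give

$$
n^*\asymp K^{1-1/(2^{d+2}-1)} .
$$

If the hypothesis includes the constraint $\vartheta_d<0$, the closure of the family is still semialgebraic. It is no longer algebraic, since a form vanishing for $\vartheta_d<0$ vanishes for all $\vartheta$ by analyticity. The sample size then rises to order $K/\log K$.

**Example 5.4 (Conway–Maxwell–Poisson distribution).** Let $p(k)\propto\lambda^k/(k!)^\nu$ on $\{0,\dots,R\}$, $R\ge3$. The second differences at $k=1$ and $k=2$ map $W$ onto the line spanned by $(\log2,\log(3/2))$. This line has irrational slope, so $W$ is not rational. Hence $n^*=K^{1-o(1)}$.

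**Example 5.5 (Homogeneity of odds ratios).** Let each stratum be an $a\times b$ table, $a,b\ge2$, and let $W$ consist of the sums of a row effect and a column effect. An unknown common carrier means that all strata share their odds ratios. The circuits are the cycles of the complete bipartite graph with alternating signs, so $c=\min\{a,b\}$. Theorem 4.2 gives

$$
n^*\asymp K^{1-1/(4\min\{a,b\}-1)} .
$$

For square tables of sizes $2,3,4$, the exponents are $6/7$, $10/11$ and $14/15$.

## 6 Goodness-of-fit testing for the Poisson distribution

We now take $\mathcal X=\mathbb N_0$ without truncation. Let $M$ be the family of all Poisson laws, including the point mass at zero. Fix $\mu_0>0$, and assume under both hypotheses that every $p_z$ has mean at most $\mu_0$. The proof of the following result is in Appendix F.

**Theorem 6.1.** *For all sufficiently small $\varepsilon$ there is a constant $C$ such that, for large $K$,*

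$$
K^{6/7}\exp\Big(-\frac{C\log K}{\log\log K}\Big)\ \le\ n^*(K,\varepsilon)\ \le\ CK^{6/7}.
$$

*The upper bound is attained by the block test built from the Stein characterization (1).*

# Appendix

## A Proofs of Propositions 2.2 and 2.3

**Proof of Proposition 2.2.** Let $\varphi$ be a characterization of order $r$, and let $\mu,\nu$ be as in Definition 2.1(b). Then $\int\varphi\,d\nu=\int\varphi\,d\mu=0$, so $\nu(M)=1$. Hence $\underline r\le\overline r$.

Let $M$ be determined at order $r$. Suppose that all forms of degree $r$ vanishing on $M$ also vanish at some $p^*\in\mathcal P\setminus M$. Then $(p^*)^{\otimes r}$ is a linear combination of tensors $p^{\otimes r}$ with $p\in M$. Move the negative terms to the side of $p^*$. Summing all coordinates shows that both sides have the same total weight, and normalizing contradicts determination. Thus these forms cut out $M$, and the sum of squares of a basis is a characterization of order $2r$.

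If $M$ is algebraic, finitely many forms of a common degree cut it out, and their sum of squares is a characterization. The converse is immediate. Finally, $p^\circ$ is a mixture that gives positive weight to any prescribed pmf, so $\underline r\ge2$. ∎

**Lemma A.1.** *Let $E\subset\mathcal P$ be compact with $E\cap M\ne\emptyset$. Suppose that every form of degree $j$ which is nonnegative on $E$ and zero on $E\cap M$ vanishes on $E$. Then, for every $p^*\in E$, there are finitely supported probability measures $\mu$ on $E\cap M$ and $\nu$ on $E$ with $\nu(\{p^*\})>0$ and $\int p^{\otimes j}d\mu=\int p^{\otimes j}d\nu$.*

*Proof.* Let $C_0\subset C_1$ be the convex hulls of the tensors $p^{\otimes j}$ for $p\in E\cap M$ and $p\in E$, respectively. Take $y$ in the relative interior of $C_0$.

Suppose $y$ were on the relative boundary of $C_1$. Then some affine function would vanish at $y$, be nonnegative on $C_1$, and not vanish identically there. It would vanish on $C_0$, and composing it with $p\mapsto p^{\otimes j}$ would contradict the assumption. So $y$ is in the relative interior of $C_1$. Hence $y=\beta(p^*)^{\otimes j}+(1-\beta)y'$ for some $\beta>0$ and $y'\in C_1$. ∎

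**Proof of Proposition 2.3.** Sums of squares give $\overline r\le2s$. It suffices to verify the assumption of Lemma A.1 for $j=2s-1$ and some $E\not\subset M$.

In (a), let $E$ be the intersection of the line with $\mathcal P$. The $s$ strictly positive points are interior points of this segment. A nonnegative polynomial that vanishes there has $s$ double zeros, so it is zero if its degree is at most $2s-1$.

In (b), let $E=\mathcal P$. Near $p^\circ$, the real zeros of $f$ form a smooth hypersurface $H$ of $\mathbb R^{\mathcal X}$. The ideal of $H$ contains the prime ideal $(f)$ and has the same dimension, so the two ideals are equal. A nonnegative form $\varphi$ that vanishes on $M$ is therefore of the form $ff_1$. Since $f$ changes sign across $H$, the factor $f_1$ vanishes on $H$ as well. Thus $f^2$ divides $\varphi$, which forces $\varphi=0$ in degree $2s-1$. ∎

## B Proof of Theorem 3.1: upper bounds

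We let the sample size be Poisson with mean $n$. This changes $n^*$ by at most a constant factor, because our tests will have errors at most $1/10$. The stratum sizes $N_z$ are then independent and Poisson with means $\lambda_z=nw_z$.

**The block test.** For a kernel $g$ of order $r$ with $|g|\le1$ and expectation $\varphi$, let $S(g)$ be its sum over $\lfloor N_z/r\rfloor$ disjoint blocks in each stratum. Put $b(\lambda)=\mathbb E\lfloor N/r\rfloor$ for $N\sim\mathrm{Po}(\lambda)$. Then

$$
\mathbb ES(g)=\sum_zb(\lambda_z)\varphi(p_z),\qquad\operatorname{Var}S(g)\le2n. \tag{3}
$$

For the variance, condition on $N_z$ and use that $\lfloor N/r\rfloor$ has mean at most $\lambda$. Its variance is also at most $\lambda$, as it is a 1-Lipschitz function of the integer $N$. Moreover,

$$
c_r\min\{\lambda,\lambda^r\}\le b(\lambda)\le\lambda
$$

for some $c_r>0$.

Let $g$ be a characterization, scaled so that $|g|\le1$. By compactness, $\varphi(p)\ge\kappa>0$ whenever $\operatorname{dist}(p,M)\ge\varepsilon/2$. Under $\mathbf H_0$ we have $\mathbb ES(g)=0$.

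Under $\mathbf H_1$, the strata at distance at least $\varepsilon/2$ have total weight at least $\varepsilon/4$. Those among them with $w_z\ge\varepsilon/(8K)$ have total weight at least $\varepsilon/8$. All other terms in (3) are nonnegative, so

$$
\mathbb ES(g)\ge\kappa c_r\,\frac{n\varepsilon}{8}\,\min\Big\{1,\Big(\frac{n\varepsilon}{8K}\Big)^{r-1}\Big\}. \tag{4}
$$

For $n=CK^{1-1/(2r-1)}$ with $C$ large, the right-hand side exceeds any prescribed multiple of $\sqrt n$. By Chebyshev's inequality, rejecting when $S(g)>5\sqrt n$ has both errors at most $1/10$. This proves the upper bound in (a).

**The bound $K/\log K$.** Let $f(v)$ be the $\ell^1$-distance from $v$ to the cone $\{\lambda p:\lambda\ge0,\ p\in M\}$. This function is 1-Lipschitz, and $0\le f(v)\le|v|$. Put $v_z=\lambda_zp_z$ and $F=\sum_zf(v_z)$. Then $F=0$ under $\mathbf H_0$, and $F\ge n\varepsilon/2$ under $\mathbf H_1$ by (2). It suffices to estimate $F$ with mean absolute error less than $n\varepsilon/40$.

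Set $L=\log K$, $\Lambda=32L$ and $J=\lfloor L/(4m\log28)\rfloor$. Let $\Theta_x$, $x\in\mathcal X$, be independent with the Jackson density on $[-\pi,\pi]$. This is an even, nonnegative trigonometric polynomial of degree at most $J$, and $\mathbb E\Theta_x^2=O(J^{-2})$. For $v(x)=\Lambda\sin^2(\omega_x/2)$, define

$$
P(v)=\mathbb E f\Big(\big(\Lambda\sin^2((\omega_x+\Theta_x)/2)\big)_{x\in\mathcal X}\Big).
$$

This is an even trigonometric polynomial in each $\omega_x$, hence a polynomial of degree at most $J$ in each $v(x)$. From $|\sin^2(a+b)-\sin^2a|\le2|b\sin a|+b^2$ we get

$$
|P(v)-f(v)|\lesssim\sqrt{|v|/L}+1/L,\qquad v\in[0,\Lambda]^{\mathcal X}. \tag{5}
$$

We use Bernstein's inequality: a polynomial $G$ of degree at most $J$ with $|G|\le1$ on $[-1,1]$ satisfies

$$
|G(y)|\le\big(|y|+|y^2-1|^{1/2}\big)^J,\qquad y\in\mathbb C. \tag{6}
$$

Write $P(v)=\sum_uc_u(v/\Lambda)^u$. Since $|P|\le m\Lambda$ on the cube, (6) and Cauchy's estimate on the unit polydisc give $|c_u|\le m\Lambda7^{mJ}$. Hence $\sum_u|c_u|\le m\Lambda14^{mJ}$.

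For independent Poisson counts $U$ with mean vector $v$, let $\widehat P(U)$ be the unbiased estimator of $P(v)$ that replaces powers by falling factorials. For $N\sim\mathrm{Po}(\lambda)$,

$$
\mathbb E\big[(N)_k^2\big]=\sum_j\binom kj^2j!\,\lambda^{2k-j}\le(\lambda+k)^{2k}.
$$

Therefore

$$
\big(\mathbb E\widehat P(U)^2\big)^{1/2}\le m\Lambda K^{1/4}\max\{1,|v|/\Lambda\}^{mJ}. \tag{7}
$$

Take two independent Poisson samples, with counts $U_z$ and $U'_z$. Call $z$ *light* if $|U'_z|\le\Lambda/2$. Estimate $f(v_z)$ by $\widehat P(U_z)$ if $z$ is light, and by $f(U_z)$ otherwise. There are three contributions to the error.

1. *Light strata with $\lambda_z\le\Lambda$.* By (5), their total bias is $O(\sqrt{Kn/L}+K/L)$. Their centered errors are independent, and by (7) the sum has standard deviation $O(K^{3/4}L)$.

2. *Light strata with $\lambda_z>\Lambda$.* Such a stratum is light with probability at most $e^{-\lambda_z/8}$. The last factor in (7) is at most $e^{\lambda_z/16}$. Each therefore contributes $O(LK^{1/4}e^{-\Lambda/16})$, and the total is $o(1)$.

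3. *The remaining strata.* Here $\mathbb E|f(U_z)-f(v_z)|\le\sqrt{m\lambda_z}$, which is $O(\lambda_z/\sqrt L)$ if $\lambda_z\ge\Lambda/8$. If $\lambda_z<\Lambda/8$, the stratum fails to be light with probability at most $(e/4)^{\Lambda/2}\le K^{-6}$. The total is $O(n/\sqrt L)+o(1)$.

For $n=CK/L$, the mean absolute error is thus $n(O(C^{-1/2})+o(1))$. A large $C$ completes the proof. ∎

## C Proof of Theorem 3.1: lower bounds

Let $\Pi_0,\Pi_1$ be probability measures on $\{v\ge0:|v|\le\Lambda\}$, where $\Lambda\ge1$. They may depend on $K$, as may $\Lambda$. Draw $V_1,\dots,V_K$ independently from $\Pi_i$, and let the joint pmf of $(Z,X)$ be proportional to $V_z(x)$. Put

$$
Q_i(u)=\int e^{-|v|}\frac{v^u}{u!}\,d\Pi_i(v),\qquad s=\int|v|\,d\Pi_1 .
$$

**Lemma C.1.** *Suppose that $\int|v|\,d\Pi_0\ge s$ and $Ks/\Lambda\to\infty$.*

*(i) Let $\beta>0$ be fixed, and let $F$ be a set of pmfs with $\int|v|\,\mathbf 1\{v/|v|\in F\}\,d\Pi_1\ge\beta s$. Under $\Pi_1$, the strata with $p_z\in F$ have total weight at least $\beta/2$ with probability tending to one.*

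*(ii) Suppose that $\mathbf H_i$ holds under $\Pi_i$ with probability tending to one, for $i=0,1$, and that $d_{\rm TV}(Q_0^{\otimes K},Q_1^{\otimes K})\le1/4$. Then $n^*\ge Ks/4$ for large $K$.*

*Proof.* A variable with values in $[0,\Lambda]$ has variance at most $\Lambda$ times its mean. So $\sum_z|V_z|$, and its part belonging to $F$, divided by their means, tend to one in probability. This gives (i).

For (ii), observe independent Poisson counts with means $V_z(x)$. Their law is $Q_i^{\otimes K}$. In random order they form an i.i.d. sample from the joint pmf, and its size is at least $Ks/4$ with probability tending to one. A test with $n\le Ks/4$ would therefore distinguish the two laws with error sum at most $2/3+o(1)$. The bound on the total variation distance forces an error sum of at least $3/4$. ∎

**Lemma C.2.** *Let $q\ge0$ with $|q|\le1$, and let $t,\tau\in(0,1]$. Let $\Pi'_0,\Pi'_1$ be probability measures on $\{0\le v\le\tau q\}$ with equal moments of all orders less than $r$. Put $\Pi_i=t\delta_q+(1-t)\Pi_i'$. If $K\tau^{2r}/t\le1/300$, then $d_{\rm TV}(Q_0^{\otimes K},Q_1^{\otimes K})\le0.23$.*

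*Proof.* Expand $e^{-|v|}$ in its power series. In $Q_1(u)-Q_0(u)$, the terms $|v|^kv^u$ with $k+|u|<r$ cancel. The other terms satisfy $0\le|v|^kv^u\le\tau^rq^u$. Hence

$$
|Q_1(u)-Q_0(u)|\le e\tau^r\frac{q^u}{u!},\qquad Q_0(u)\ge\frac te\,\frac{q^u}{u!}.
$$

It follows that $\chi^2(Q_1,Q_0)\le e^4\tau^{2r}/t$. The distance between the products is at most $\frac12(e^{e^4/300}-1)^{1/2}<0.23$. ∎

**Lower bound in (a).** Let $r=\underline r$. There are $\mu,\nu$ with equal moments up to order $r-1$ such that $\mu(M)=1$ and $\nu(F)>0$, where $F=\{p:\operatorname{dist}(p,M)\ge\eta\}$ for some $\eta>0$. Let $\Pi'_0,\Pi'_1$ be the laws of $tp$ under $\mu,\nu$.

Apply Lemma C.2 with $q=p^\circ$, $\tau=t/\min_xp^\circ(x)$ and $t=c_0K^{-1/(2r-1)}$, where $c_0$ is small. We have $t\le s\le2t$, and Lemma C.1(i) applies with $\beta=\nu(F)/4$. Thus $D\ge\eta\nu(F)/8$ under $\Pi_1$ with probability tending to one. Lemma C.1(ii) gives $n^*\ge Kt/4$, as claimed.

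**Lower bound in (b).** As $M$ is not algebraic, there is a $p^*\in\mathcal P\setminus M$ at which every form that vanishes on $M$ vanishes. Spaces of forms of a given degree are finite-dimensional, so

$$
\theta_i=\sup\Big\{|\psi(p^*)|:\ \psi\text{ a form of degree }i,\ \max_M|\psi|\le1\Big\}<\infty .
$$

Let $J\ge2$, and let $\theta,B\ge1$ satisfy

$$
\theta_i\le\theta B^{i-1},\qquad1\le i\le J. \tag{8}
$$

For every $J$ this is possible with $\theta=\theta_1$ and a suitable $B=B(J)$. For $t>0$, put $\Lambda'=t+6BJ^2t$ and $E=\{\lambda p:p\in M,\ t\le\lambda\le\Lambda'\}$. We claim that every polynomial $\psi$ of degree at most $J$ with $\psi(0)=0$ satisfies

$$
|\psi(tp^*)|\le2e^3\theta t\,\max_{v\in E}\frac{|\psi(v)|}{|v|}. \tag{9}
$$

To prove this, suppose that the maximum is at most one, and let $\psi_i$ be the homogeneous parts of $\psi$. For $p\in M$, the polynomial $G(\lambda)=\sum_i\psi_i(p)\lambda^{i-1}$ is bounded by one on $[t,\Lambda']$. The substitution $y=(\Lambda'+t-2\lambda)/(\Lambda'-t)$ maps this interval onto $[-1,1]$. It maps the complex disc $|\lambda|\le2Bt$ into $|y-1|\le J^{-2}$. By (6), $|G|\le(1+3/J)^J\le e^3$ on that disc, and Cauchy's estimate gives $\max_M|\psi_i|\le e^3(2Bt)^{1-i}$. Using (8),

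$$
|\psi(tp^*)|\le\sum_{i=1}^Jt^i\,\theta B^{i-1}e^3(2Bt)^{1-i}\le2e^3\theta t,
$$

which proves (9).

By the Hahn–Banach and Riesz theorems, there is a signed measure $\sigma$ on $E$ such that $\psi(tp^*)=\int\psi\,d\sigma$ for all these $\psi$, and $\int|v|\,d|\sigma|\le2e^3\theta t$. In particular $|\sigma|(E)\le2e^3\theta$. Put $\beta=(1+2e^3\theta)^{-1}$. Complete

$$
\beta\sigma^+\qquad\text{and}\qquad\beta(\delta_{tp^*}+\sigma^-)
$$

to probability measures $\Pi_0$ and $\Pi_1$ by adding mass at the origin. Their moments agree up to order $J$, and $\beta t\le s\le t$. The atom at $tp^*$ contributes at least $\beta s$ to $s$.

Expanding $e^{-|v|}$ and summing over $u$ gives

$$
d_{\rm TV}(Q_0,Q_1)\le\sum_{j>J}\frac{(2\Lambda')^j}{j!}\le\sum_{j>J}(39BJt)^j .
$$

For $J\le\log_2(4K)$, choose

$$
t=\frac{(4K)^{-1/J}}{39BJ}. \tag{10}
$$

The last sum is then at most $1/(4K)$, so the product measures are at distance at most $1/4$. Also $\Lambda'\le J$. For fixed $J$, Lemma C.1 with $\Lambda=J$ now yields

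$$
n^*\ge\beta Kt/4\qquad\text{for all }\varepsilon\le\beta\operatorname{dist}(p^*,M)/2. \tag{11}
$$

With $\theta=\theta_1$, this range of $\varepsilon$ does not depend on $J$. Thus $n^*\ge c_JK^{1-1/J}$ for every $J$ and all large $K$, which proves (b).

**Lower bound in (c).** We use the following consequence of the theorem of Sadullaev (1983). If $V\subset\mathbb C^m$ is an irreducible algebraic variety, $E_0\subset V$ is compact and not pluripolar in $V$, and $z\in V$, then there is a $C_0$ such that

$$
|\psi(z)|\le C_0^{\deg\psi}\max_{E_0}|\psi|\qquad\text{for all polynomials }\psi .
$$

A semialgebraic set is a finite union of connected semialgebraic analytic manifolds. The complex Zariski closure of each is irreducible, and its complex dimension equals the real dimension of the manifold (Bochnak et al., 1998, Sections 2.8, 2.9 and 8.4). Every polynomial that vanishes on $M$ vanishes at $p^*$. So $p^*$ lies in the Zariski closure $V$ of one of these manifolds $S\subset M$, and $\dim S\ge1$ because $p^*\notin M$.

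Being Zariski dense in $V$, the manifold $S$ contains a regular point of $V$. In suitable holomorphic coordinates near that point, $S\subset V$ is an open piece of $\mathbb R^k\subset\mathbb C^k$. It therefore contains a compact set that is not pluripolar in $V$. Sadullaev's theorem gives $\theta_i\le C_0^i$ for all $i$.

Hence (8) holds with $\theta=B=C_0$ for all $J$ simultaneously. Take $J=\lfloor\log_2(4K)\rfloor$ in (10), so that $t\asymp1/\log K$. The assumptions of Lemma C.1 still hold, and (11) gives $n^*\gtrsim K/\log K$. ∎

## D Proof of Theorem 3.2

Suppose that $M$ is determined at order $r$. The compact convex sets

$$
\Big\{\int p^{\otimes r}d\mu:\ \mu(M)=1\Big\}\quad\text{and}\quad\Big\{\int p^{\otimes r}d\nu:\ \int\operatorname{dist}(p,M)\,d\nu\ge\varepsilon/2\Big\} \tag{12}
$$

are disjoint, and so are at a positive distance from each other.

For (a), let $r=\underline r$ and $\omega=\varepsilon/(4K)$. By Poisson thinning, stratum $z$ yields $\lfloor w_z/\omega\rfloor$ independent samples from $p_z$, each of size $\mathrm{Po}(n\omega)$. There are $K'\asymp K$ such pieces, and the discarded weight is at most $\varepsilon/4$. Under $\mathbf H_1$, their average distance from $M$ is therefore at least $\varepsilon/2$.

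Let $\pi$ be the probability that a piece has at least $r$ observations. Tabulate the first $r$ observations of all such pieces and divide by $K'\pi$. The result is an unbiased estimator of the average of $p_z^{\otimes r}$ over the pieces, with variance at most $1/(K'\pi)$ in each coordinate. For $n=CK^{1-1/r}$ we have $K'\pi\gtrsim C^r$, so a large $C$ separates the sets in (12).

Conversely, let $w_z=1/K$. Draw the $p_z$ independently from $\mu$ or from $\nu$, as in the lower bound of Theorem 3.1(a). Under $\nu$, the law of large numbers keeps $D$ bounded away from zero. For a Poisson sample with mean $2n$, the two laws of the data can be coupled to agree unless some stratum has at least $r$ observations. This event has probability at most $K(2n/K)^r$. Hence $n^*\gtrsim K^{1-1/r}$.

For (b), let $k\ge\underline r$. The empirical law of the $K$ observed tuples estimates the average of $p_z^{\otimes k}$ with error $O(K^{-1/2})$, and (12) applies with $r=k$. If $k<\underline r$, the same two priors give identical laws of the data. ∎

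## E Proofs of Proposition 4.1 and Theorem 4.2

For rational $W$ and a circuit $u$, put

$$
f_{h,u}(p)=a\,p^{u^+}-b\,p^{u^-},\qquad(a,b)=\frac{(h^{u^-},h^{u^+})}{\max\{h^{u^-},h^{u^+}\}}.
$$

These forms vanish on $M_h$. That circuits cut out a toric variety is classical (Eisenbud and Sturmfels, 1996). We need a quantitative version that is uniform in $h$.

**Lemma E.1.** *Let $0<\eta\le1$. If $|f_{h,u}(p)|\le\eta^c$ for all circuits $u$, then $\operatorname{dist}(p,M_h)\le2m\eta$.*

*Proof.* Put $\ell=(p-\eta)_+$ and $U=p+\eta$. We seek $y\in W$ with $\ell\le he^y\le U$, which confines each $y(x)$ to an interval $I_x$. By Theorem 22.6 of Rockafellar (1970), either such a $y$ exists, or some vector $u\in W^\perp$ of minimal support satisfies $\sum_xu(x)I_x\subset(0,\infty)$. It therefore suffices to prove $a\ell^{u^+}\le bU^{u^-}$ for every circuit.

This is clear if $\ell^{u^+}=0$. Otherwise $p^{u^+}\ge\ell^{u^+}+\eta^c$, and in any case $U^{u^-}\ge p^{u^-}+\eta^c$. Hence

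$$
bU^{u^-}-a\ell^{u^+}\ge-f_{h,u}(p)+(a+b)\eta^c\ge0 .
$$

Thus $|he^y-p|\le m\eta$ for some $y\in W$. Normalizing at most doubles this distance. ∎

**Proof of Proposition 4.1.** For rational $W$, Lemma E.1 shows that the circuit forms cut out $M_h$.

Otherwise, let $W'$ be the orthogonal complement of the integer vectors in $W^\perp$. Then $W'\supsetneq W$. Let $\sum_uc_up^u$ be a form that vanishes on $M_h$, so that $\sum_uc_uh^ue^{u\cdot y}=0$ for all $y\in W$. Group the exponents $u$ according to the functionals they induce on $W$. Distinct exponentials are linearly independent, so $\sum c_uh^u=0$ within each group.

Exponents in the same group also induce the same functional on $W'$. The form therefore vanishes at $he^y$ for all $y\in W'$. For $y\in W'\setminus W$, the normalization of $he^y$ is not in $M_h$, since every strictly positive $p\in M_h$ has $\log(p/h)\in W$. Thus $M_h$ is not algebraic. ∎

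**Proof of Theorem 4.2.** *Upper bound.* Put $r=2c$. On $\mathcal P$, the function $\varphi_h=\sum_uf_{h,u}^2$ is the expectation of a kernel $g_h$ of order $r$, and these kernels are bounded uniformly in $h$. Rescale them by a common factor so that $|g_h|\le1$. Then $\varphi_h(p)\le r\operatorname{dist}(p,M_h)$. By Lemma E.1, $\varphi_h(p)\ge\kappa>0$ whenever $\operatorname{dist}(p,M_h)\ge\varepsilon/2$, with $\kappa$ independent of $h$.

Apply (3) to the indicators of the $m^r$ tuples. By linearity and Markov's inequality, with probability at least $9/10$,

$$
\sup_h|S(g_h)-\mathbb ES(g_h)|\le15m^r\sqrt n .
$$

Reject if $\inf_hS(g_h)>15m^r\sqrt n$. Under $\mathbf H_0$ we have $\inf_h\mathbb ES(g_h)=0$, and under $\mathbf H_1$ the bound (4) holds for every $h$. So $n\asymp K^{1-1/(2r-1)}$ observations suffice.

*Lower bound.* Let $u$ be a circuit of degree $c$ with support $\mathcal X'$. Let $M'$ be the set of pmfs on $\mathcal X'$ at which $f(p)=p^{u^+}-p^{u^-}$ vanishes. This binomial is irreducible, since the entries of $u$ are coprime. Its gradient at the uniform pmf $p^\circ$ on $\mathcal X'$ is a nonzero multiple of $u$.

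Fix a pmf $p^*$ on $\mathcal X'$ with $f(p^*)\ne0$. Lemma A.1 and the proof of Proposition 2.3(b) give $\mu$ on $M'$ and $\nu$ with $\nu(\{p^*\})>0$, whose moments agree up to order $2c-1$. Use them in the construction for Theorem 3.1(a), on the set $\mathcal X'$. It remains to check the two hypotheses.

By minimality of the support, the restrictions of vectors in $W$ to $\mathcal X'$ form the hyperplane $u^\perp$. By Lemma E.1, applied on $\mathcal X'$, the set $M'$ is the closure of the corresponding exponential family with carrier $1$. Let $h=1$ on $\mathcal X'$, and let $h\downarrow0$ elsewhere. Then $\operatorname{dist}(p,M_h)\to0$ for each $p\in M'$. Hence $D=0$ under $\Pi_0$.

For any $h$, any two members $q,q'$ of $M_h$ satisfy $q^{u^+}(q')^{u^-}=q^{u^-}(q')^{u^+}$. The pair $(p^\circ,p^*)$ violates this identity. By continuity, there is an $\eta>0$ such that every $M_h$ is at distance at least $\eta$ from $p^\circ$ or from $p^*$. By Lemma C.1(i), under $\Pi_1$ each of these two pmfs occurs on strata of total weight bounded away from zero, with probability tending to one. So $D$ is bounded away from zero, and Lemma C.1(ii) completes the proof. ∎

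## F Proof of Theorem 6.1

*Upper bound.* Put

$$
G_{k\ell}(x,y)=(k+1)\mathbf 1\{x=k+1,\,y=\ell\}-(\ell+1)\mathbf 1\{x=\ell+1,\,y=k\}.
$$

The bounded kernel $\sum_{k,\ell}2^{-k-\ell}G_{k\ell}(x_1,x_2)G_{k\ell}(x_3,x_4)$ has expectation (1). If $\varphi(p)=0$, choosing $\ell$ with $p(\ell)>0$ gives $(k+1)p(k+1)=\lambda p(k)$ for all $k$, so $p$ is Poisson. The converse is clear.

The pmfs with mean at most $\mu_0$ form a compact subset of $\ell^1$, and $\varphi$ is continuous on it. Thus (3) and (4) apply with $r=4$.

*Lower bound.* Put $a=\mu_0/4$. Let $R$ be the least integer such that $\mathrm{Po}(2a)$ has mass at most $K^{-2}$ above $R$. Then $R\to\infty$ and $R=O(\log K/\log\log K)$. Let $q_1,q_2$ be the restrictions of $\mathrm{Po}(a),\mathrm{Po}(2a)$ to $\{0,\dots,R\}$, without renormalization. We have $q_1\le e^aq_2$ and $q_2\le2^Rq_1$. With $A=3e^a2^R$, both $Aq_1-q_2$ and $Aq_2-q_1$ are nonnegative.

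On the $(x,y)$-plane, define the positive measure

$$
\alpha=\delta_{(1,1)}+\frac{2A-1}{2A(A+2)}\big(\delta_{(A,-1)}+\delta_{(-1,A)}\big)+\frac{A-3}{4A(A+2)}\big(\delta_{(2A,1)}+\delta_{(1,2A)}\big).
$$

Direct substitution shows that $xy$, $x^2y$ and $xy^2$ have integral zero under $\alpha$. For $j=1,2,3$, we have $\int x^jd\alpha=\int y^jd\alpha=O(A^{j-1})$. Solving a Vandermonde system gives a signed measure on $\{A,2A,3A\}$ with these three moments and total variation $O(1/A)$. Place a copy of it on each coordinate axis and call the sum $\sigma$.

The measures $\sigma^+$ and $\alpha+\sigma^-$ have the same moments of orders one to three. Their total masses and their integrals of $|x|+|y|$ are bounded. Multiply both by a small fixed constant, and complete them to probability measures by adding mass at the origin. Let $\Pi'_0,\Pi'_1$ be their images under

$$
(x,y)\mapsto t(xq_1+yq_2).
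$$

These measures are supported on $\{0\le v\le\tau q_2\}$ with $\tau=O(At)$. Lemma C.2 applies with $q=q_2$, $r=4$ and $t=c_0(KA^8)^{-1/7}$ for small $c_0$. Moreover $s\asymp t$.

For large $K$, every conditional pmf under $\Pi_1$ has mean at most $2a+o(1)\le\mu_0$. The atom $(1,1)$ contributes a fixed fraction of $s$. Its pmf converges to $(\mathrm{Po}(a)+\mathrm{Po}(2a))/2$, which is at positive distance from the Poisson family. By Lemma C.1(i), $D$ is bounded away from zero with probability tending to one.

Under $\Pi_0$, every intensity is a multiple of $q_1$ or $q_2$, with factor at most one for large $K$. Replace these by the same multiples of the full Poisson laws. Then $\mathbf H_0$ holds, the mean intensity does not decrease, and the law of the counts changes by at most $K\cdot K^{-2}$ in total variation. Lemma C.1(ii) gives

$$
n^*\gtrsim Kt\asymp K^{6/7}A^{-8/7}.
$$

Since $\log A=O(\log K/\log\log K)$, the theorem follows. ∎
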